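\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\D}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\md}{\partial^{\bullet}}
\newcommand{\tv}{\tilde v}
\DeclareMathOperator{\dive}{div}

\title[Sharp interface limit at low Mach number]{On the sharp interface limit for Navier--Stokes--Korteweg equations at low Mach number}
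\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Navier--Stokes--Korteweg system for a liquid and its vapour, in the low Mach number regime where the surface tension stays of order one. For well-prepared data, we prove that finite energy weak solutions converge at an algebraic rate to the solution of the incompressible two-phase Navier--Stokes equations with the Young--Laplace law, as long as the latter is smooth. The convergence of the energy at positive times, a hypothesis in earlier work, is part of the conclusion. The two phases may have any density and viscosity ratios, vacuum is allowed, and the coefficients of the quantum Navier--Stokes system are admissible. The main tool is a virial identity for the acoustic motion inside the interface, which bounds the time average of the equipartition error linearly by the relative energy.
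\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the low Mach number limit for a viscous capillary fluid with two phases. The model is the Navier--Stokes--Korteweg system (NSK) \cite{K,DS,AMW} on $(0,T)\times\T^d$, $d\geq2$. In the scaling of Section \ref{sec:scaling} it reads
\begin{equation}\label{eq:NSK}
\begin{cases}
\partial_t\rho+\dive(\rho u)=0,\\
\partial_t(\rho u)+\dive(\rho u\otimes u)+\frac1\eps\nabla p(\rho)=\dive\mathbb S+\eps\dive\mathbb K.
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, $\sqrt\eps$ is the Mach number, and
\begin{align*}
\mathbb S&=2\mu(\rho)\D u+\lambda(\rho)\dive u\,\I,\\
\mathbb K&=\Big(\rho\dive(K\nabla\rho)-\tfrac12(\rho K'-K)|\nabla\rho|^2\Big)\I-K\nabla\rho\otimes\nabla\rho,\qquad K=K(\rho).
\end{align*}
The pressure is $p=\rho W'-W$ and the energy is
\begin{equation}\label{eq:en}
E=\int_{\T^d}\frac12\rho|u|^2+e\dd x,\qquad e=\frac\eps2K(\rho)|\nabla\rho|^2+\frac1\eps W(\rho).
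\end{equation}
The classical model has $K=1$. The quantum Navier--Stokes equations (QNS) correspond to $\mu=\nu\rho$, $\lambda=0$ and $K=\kappa^2/\rho$.

When $W$ is convex, the density tends to a constant at low Mach number and one recovers the incompressible Navier--Stokes equations. This was shown for weak solutions in \cite{LM,DG} without capillarity, and by Antonelli, Hientzsch and Marcati \cite{AHM} for QNS with fixed $\kappa$. In that setting the Korteweg tensor leaves no trace in the limit. The tensor was introduced, however, to explain surface tension, and for this $W$ must have two wells $0<\rho_-<\rho_+$. The fluid is then expected to split into regions $\Omega_\pm(t)$ of density $\rho_\pm$, separated by a layer of width $\eps$ around a hypersurface $\Gamma(t)$, and to obey
\begin{equation}\label{eq:TP}
\begin{cases}
\rho_\pm(\partial_tv+v\cdot\nabla v)+\nabla\pi=\mu_\pm\Delta v,\quad \dive v=0&\text{in }\Omega_\pm(t),\\
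[v]=0,\quad [2\mu_\pm\D v-\pi\I]\,n=\sigma(\dive n)\,n&\text{on }\Gamma(t),\\
\Gamma(t)\text{ moves with normal velocity }v\cdot n.
\end{cases}
\end{equation}
The unit normal $n$ points into $\Omega_+$, brackets denote the value from $\Omega_+$ minus the value from $\Omega_-$, and
\[
\mu_\pm=\mu(\rho_\pm),\qquad \sigma=\int_{\rho_-}^{\rho_+}\sqrt{2WK}\dd\rho.
\]
Our goal is to derive \eqref{eq:TP} from \eqref{eq:NSK}.

For minimizers of the energy, the passage to a sharp interface goes back to Modica \cite{Mo}. Interface conditions for Korteweg fluids were studied by asymptotic methods in \cite{HKK,DGKR}. The closest result to ours is due to Abels, Daube, Kraus and Kr\"oner \cite{ADKK}. They reach a weak form of \eqref{eq:TP} by compactness, under the assumption that the energy of the solutions converges in a suitable sense. To our knowledge, no convergence theorem with hypotheses on the initial data alone was known.

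The obstacle is the profile of the layer. The tension it exerts is the integral of $\eps K|\nabla\rho|^2$ across it. To identify this with $\sigma$, one needs the \emph{discrepancy}
\begin{equation}\label{eq:disc}
\fd=\frac\eps2K(\rho)|\nabla\rho|^2-\frac1\eps W(\rho)
\end{equation}
to be negligible, although the flow keeps stretching the layer. In incompressible phase field models the profile is restored by a diffusion term in the equation for the order parameter. Convergence is known for several such models \cite{AL,HL,AFM}, and it can fail when the diffusion is too weak \cite{ALe}. The continuity equation in \eqref{eq:NSK} has no diffusion at all.

We measure the distance between the two flows by a relative energy $\cE$ of the type introduced by Fischer and Hensel \cite{FH} and, for diffuse interfaces, by Fischer, Laux and Simon \cite{FLS}; see also \cite{JS}. It only gives $\int|\fd|\lesssim\sqrt\cE$, which is too weak for Gronwall's lemma. Our main estimate, Theorem \ref{thm:equi}, replaces $\sqrt\cE$ by $\cE$ after integration in time against a smooth function. It uses the compressibility of the layer. To first order, $\fd$ is the force conjugate to the width of the layer, and a layer of mass $O(\eps)$ cannot sustain such a force. To exploit this we test the momentum equation with a field that dilates the optimal profile and follows the actual position of the interface on the acoustic scales $|x|\sim\eps$, $t\sim\eps^{3/2}$. The field is smooth, so neither additional regularity nor the Bresch--Desjardins entropy is needed.

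Two further difficulties come from the viscosity. If $\mu_+\neq\mu_-$, as is always the case for QNS, then $\nabla v$ jumps across $\Gamma$ and the jump has to be moved to the actual interface. The idea of doing so by a corrector is from \cite{FH}. We use a corrector which is linear in the phase error and is given by a Fourier multiplier. Moreover, if $\mu(0)=0$, the dissipation does not control the velocity across thin sheets of vacuum. We treat these sheets as cracks and apply the Korn inequality of \cite{CCS}.

Section \ref{sec:pre} contains the definitions and the main result. In Section \ref{sec:est} we collect the bounds that follow from the relative energy. Section \ref{sec:ac} deals with the acoustic motion, and Section \ref{sec:conv} completes the proof. Appendix \ref{app:ex} gives the existence of solutions for the classical model, and Appendix \ref{app:cor} proves the estimates on the corrector.

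\section{Preliminaries}\label{sec:pre}

\subsection*{Notations}
We write $(\nabla v)_{ij}=\partial_jv_i$, and $\D v$ is the symmetric part of $\nabla v$. The symmetric part of $a\otimes b$ is $a\odot b$, and $\mathbf P$ is the Leray projector. Integrals without a domain or a differential are over $\T^d$. The notations $A\lesssim B$ and $A=O(B)$ involve constants which depend only on $d$, the constitutive functions, the constant $C_0$ in Definition \ref{def:sol} and the solution of \eqref{eq:TP} on $[0,T]$. The parameter $\eps$ is small in terms of the same quantities, and we omit it from the unknowns.

\subsection{Scaling}\label{sec:scaling}
Suppose that in dimensionless form the pressure has the coefficient $\mathrm{Ma}^{-2}$ and the Korteweg tensor has the coefficient $\kappa^2$. A transition layer then has width of order $\kappa\,\mathrm{Ma}$ and energy per unit area of order $\kappa/\mathrm{Ma}$. A finite, nonzero surface tension thus requires $\kappa\sim\mathrm{Ma}$, which is \eqref{eq:NSK}. Adding an affine function to $W$ changes $p$ by a constant, so we may normalize both wells to have height zero.

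We assume that $W,K,\mu,\lambda$ are smooth on $(0,\infty)$, that $K,\mu>0$ there, and that $W,p,\mu,\lambda$ extend continuously to $0$. The function $W\geq0$ vanishes on $[0,\infty)$ exactly at $\rho_\pm$, with $W''(\rho_\pm)>0$. Finally,
\begin{equation}\label{eq:growth}
\begin{gathered}
\rho+|p|+\rho^2K+\mu\lesssim1+W,\qquad \rho|K'|\lesssim K,\\
|\lambda|\lesssim\mu\lesssim2\mu+d\lambda,\qquad \inf_{\rho\geq1}\mu>0.
\end{gathered}
\end{equation}
For a pressure which is a $\gamma$-law at high density, this allows $K=1$ with constant positive viscosities if $\gamma\geq2$, and QNS if $\gamma>1$.

\subsection*{Weak solutions}
The expression $\sqrt K\nabla\rho$ stands for the gradient of $\int_1^\rho\sqrt K$. The pressure and the capillary stress act on a test field $\Phi$ through
\begin{multline}\label{eq:T}
\cT(\Phi)=\int\Big(\frac p\eps+\frac\eps2(\rho K'+K)|\nabla\rho|^2\Big)\dive\Phi\\
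+\int\eps K\nabla\rho\otimes\nabla\rho:\nabla\Phi+\eps\rho K\nabla\rho\cdot\nabla\dive\Phi.
\end{multline}
By \eqref{eq:growth}, this is finite when the energy is. Following the idea of \cite{FGSW}, we allow an error in the momentum equation if it is paid for by a loss of energy.

\begin{definition}\label{def:sol}
Fix $C_0>0$, and let $(\rho^0,u^0)$ have finite energy $E^0$. A dissipative solution of \eqref{eq:NSK} consists of a density $\rho\geq0$, a measurable vector field $u$, a measurable symmetric tensor $\D u$, whose trace is denoted by $\dive u$, and a function $0\leq\cD\in L^\infty(0,T)$, with the following properties.
\begin{enumerate}[(i)]
\item $\rho\in C([0,T];L^1)$, $\rho(0)=\rho^0$, $\int_1^\rho\sqrt K\in L^\infty(0,T;H^1)$, $\sqrt\rho\,u\in L^\infty(0,T;L^2)$, and the continuity equation holds in distributions.
\item For every $k\in C^1([0,\infty))$ with $k(0)=0$ and $k'\in C_c(0,\infty)$,
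\begin{equation}\label{eq:chain}
\begin{gathered}
\D(k(\rho)u)=k(\rho)\D u+u\odot\nabla k(\rho),\\
\partial_tk(\rho)+u\cdot\nabla k(\rho)+\rho k'(\rho)\dive u=0.
\end{gathered}
\end{equation}
\item For every smooth $\Phi$ and a.e. $t$,
\begin{multline*}
\bigg|\Big[\int\rho u\cdot\Phi\Big]_0^t-\int_0^t\Big(\cT(\Phi)+\int\rho u\cdot\partial_t\Phi+(\rho u\otimes u-\mathbb S):\nabla\Phi\Big)\dd t'\bigg|\\
\leq C_0\int_0^t\cD\,\|\nabla\Phi\|_{L^\infty}\dd t'.
\end{multline*}
\item For a.e. $t$, $\ E(t)+\cD(t)+\int_0^t\int\mathbb S:\D u\leq E^0$.
\end{enumerate}
If $\cD=0$ we speak of a finite energy weak solution.
\end{definition}

Condition (ii) identifies $\D u$ away from vacuum. It follows from the product and chain rules if $\rho\in L^\infty H^1$ and $u\in L^2H^1$. It also holds for weak solutions of QNS defined as in \cite{AHM}, since these satisfy $\sqrt\rho\in L^\infty H^1$ and $\rho u\in L^1W^{1,1}$. In both cases the continuity equation gives $\rho\in W^{1,1}((0,T)\times\T^d)$.

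\subsection*{Main result}
We fix a \emph{smooth solution} of \eqref{eq:TP} on $[0,T]$. This means that $\Gamma(t)=\gamma(t,\Gamma_0)$ for a smooth family of embeddings of a closed hypersurface $\Gamma_0$, not necessarily connected, and that $(v,\pi)$ agrees on $\Omega_\pm(t)$ with smooth functions $(v^\pm,\pi^\pm)$ on $[0,T]\times\T^d$. See \cite{PS} for the local theory of \eqref{eq:TP}. Let $\chi$ be the indicator function of $\Omega_+$, let $\bar\rho=\rho_+\chi+\rho_-(1-\chi)$, and let $\md=\partial_t+v\cdot\nabla$.

Choose $r>0$ such that $X(t,y,s)=\gamma(t,y)+sn$, with $y\in\Gamma_0$ and $|s|<2r$, gives coordinates near $\Gamma(t)$. We extend $n$ as $\nabla s$ and write $\nabla_\tau=(\I-n\otimes n)\nabla$. Set $\xi=\zeta(s)n$, where $\zeta\in C_c^\infty(-r/2,r/2)$ is even, nonincreasing in $|s|$, and equal to $1-s^2$ near $0$. Let $\vartheta$ be smooth, equal to $-s$ near $\Gamma$, negative in $\Omega_+$ and positive in $\Omega_-$. With $\delta=\operatorname{dist}(x,\Gamma(t))$ we have $1-|\xi|\sim\delta^2$ and $|\vartheta|\sim\delta$.

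The phase of the fluid and its error are
\[
F=F(\rho)=\frac1\sigma\int_0^\rho\sqrt{2WK}\,\mathbf 1_{(\rho_-,\rho_+)}\dd\rho'\in[0,1],\qquad m=F-\chi.
\]
Note that $F'$ is Lipschitz and that $m\vartheta=|m||\vartheta|$. We define
\begin{equation}\label{eq:rel}
N=\sigma\nabla F,\qquad \fx=e-\xi\cdot N\geq0,\qquad
\cE=\cD+\int\frac12\rho|u-v|^2+\fx+m\vartheta.
\end{equation}
We write $\cE^0$ for this quantity computed from the initial data, with $\cD=0$.

\begin{theorem}\label{thm:main}
Let a smooth solution of \eqref{eq:TP} on $[0,T]$ be given. There exist $C,\alpha,\eps_0>0$ such that, for $\eps\leq\eps_0$, every dissipative solution of \eqref{eq:NSK} with $\cE^0\leq1$ satisfies
\[
\operatorname*{ess\,sup}_{0<t<T}\Big(\cE(t)+\|\rho-\bar\rho\|_{L^1}^2\Big)+\int_0^T\!\!\int\mu(\rho)|\D u-\D v|^2\leq C(\cE^0+\eps)^\alpha.
\]
If $\mu_+=\mu_-$, the right-hand side can be replaced by $C(\cE^0+\sqrt\eps)$. If $\cE^0\to0$ as $\eps\to0$, then also
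\[
e\rightharpoonup\sigma\,\mathcal H^{d-1}|_{\Gamma(t)},\qquad
\eps K\nabla\rho\otimes\nabla\rho\rightharpoonup\sigma\,n\otimes n\,\mathcal H^{d-1}|_{\Gamma(t)}
\]
weakly-$*$ in $L^\infty(0,T;\mathcal M(\T^d))$.
\end{theorem}

Let $\theta$ be the optimal profile, that is, the increasing solution of $\theta'=\sqrt{2W(\theta)/K(\theta)}$ with $\theta(\pm\infty)=\rho_\pm$. It converges exponentially at $\pm\infty$, together with its derivatives. We fix its translation by
\begin{equation}\label{eq:centre}
\int_\R z\,\theta'(z)\dd z=0.
\end{equation}

\begin{remark}
One has $\cE^0\to0$ whenever $\rho^0\to\bar\rho(0)$ in $L^1$, $\sqrt{\rho^0}(u^0-v(0))\to0$ in $L^2$, and $\int e(0)\to\sigma\mathcal H^{d-1}(\Gamma(0))$. The smooth data $\rho^0=\theta(-\vartheta(0)/\eps)$, with $u^0$ a sufficiently fine mollification of $v(0)$, give $\cE^0\lesssim\eps^2$. The theorem says nothing about ill-prepared data, or about times after a singularity of \eqref{eq:TP}.
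\end{remark}

For the classical model, solutions to which the theorem applies always exist.

\begin{proposition}\label{prop:ex}
Let $K=1$ and $0<\inf\mu\leq\sup\mu<\infty$. There is $C_0$, independent of $\eps$, such that for all $T>0$ and all smooth data with $\rho^0>0$, system \eqref{eq:NSK} has a dissipative solution on $[0,T]$.
\end{proposition}

For QNS, global weak solutions were constructed in \cite{AS,LV}, and global strong solutions with $\kappa=\nu$ in \cite{HMZ}. These papers treat $\gamma$-law pressures, and we do not redo their constructions for a double well. For degenerate viscosities, Theorem \ref{thm:main} is therefore a statement about any given family of solutions.

\section{Uniform estimates}\label{sec:est}

From now on we consider a solution as in Theorem \ref{thm:main}. Statements at a fixed time, or on a fixed normal line, hold almost everywhere. Since $\int\xi\cdot N=-\sigma\int F\dive\xi$ is bounded, we have $E^0\lesssim1$, and so
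\begin{equation}\label{eq:basic}
E+\cE+\int_0^T\!\!\int\mu|\D u|^2\lesssim1,\qquad \int W(\rho)\lesssim\eps.
\end{equation}
Let $I=[\frac34\rho_-,2\rho_+]$. By \eqref{eq:growth} and \eqref{eq:basic}, for any function $f$,
\begin{equation}\label{eq:weight}
\int_{\{\rho\notin I\}}(1+\rho+\mu)\lesssim\eps,\qquad
\int(\rho+\mu+\rho^2K)|f|\lesssim\|f\|_{L^1}+\eps\|f\|_{L^\infty}.
\end{equation}
We denote the capillary stress by $M=\eps K\nabla\rho\otimes\nabla\rho$. The next lemma is a variant of the coercivity properties in \cite{FLS}.

\begin{lemma}\label{lem:alg}
We have $\delta^2e\lesssim\fx\leq2e$ and $|\fd|\lesssim\sqrt{e\fx}$. For $|s|<r$ we have $\eps K|\nabla_\tau\rho|^2\leq2\fx$. Moreover, for any vector $Z$,
\begin{gather}
|Z\cdot N|\lesssim\sqrt{e\fx}\,|Z|+e|Z\cdot\xi|,\label{eq:ZN}\\
M=\xi\otimes N+N\otimes\xi-(\xi\cdot N-\fd)\,\xi\otimes\xi+O(\fx).\label{eq:M}
\end{gather}
\end{lemma}

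\begin{proof}
Put $A=\sqrt{\eps K}\nabla\rho$, $q=\sqrt{2W/\eps}$ and $\tilde q=q\mathbf 1_{\{\rho_-<\rho<\rho_+\}}$. Then $N=\tilde qA$ and
\begin{equation}\label{eq:squares}
2\fx=|A-\tilde q\xi|^2+(q^2-\tilde q^2)+\tilde q^2(1-|\xi|^2).
\end{equation}
This gives the bound on $\nabla_\tau\rho$. From $|N|\leq q|A|\leq e$ we get $(1-|\xi|)e\leq\fx\leq2e$ and $(|A|-q)^2\leq2\fx$, which bounds $\fd=\frac12(|A|^2-q^2)$. Estimate \eqref{eq:ZN} follows from $N=\tilde q(A-\tilde q\xi)+\tilde q^2\xi$. Finally,
\[
M=(A-\tilde q\xi)\otimes(A-\tilde q\xi)+\xi\otimes N+N\otimes\xi-\tilde q^2\xi\otimes\xi,
\]
and $\tilde q^2=e-\fd+O(\fx)=\xi\cdot N-\fd+O(\fx)$.
\end{proof}

\subsection{Bounds on the phase error}
The excess on a normal line is
\[
\fe(t,y)=\int_{-r}^r\big(\rho|u-v|^2+\fx+|m||s|\big)\dd s,\qquad\text{so that}\quad\int_{\Gamma_0}\fe\dd y\lesssim\cE.
\]
We have $\int\xi\cdot N\dd s=-\sigma\int\zeta'F\dd s\leq\sigma$. Since $|m|\leq1$, we also have $(\int|m|\dd s)^2\lesssim\int|m||s|\dd s$. Hence
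\begin{equation}\label{eq:line}
\int_{-r}^re\dd s\lesssim1+\fe,\qquad\int_{-r}^r|m|\dd s\lesssim\sqrt\fe,\qquad\int_{-r}^r\sqrt{e\fx}\dd s\lesssim\sqrt\fe+\fe.
\end{equation}
Away from the interface,
\begin{equation}\label{eq:far}
\int_{\{\delta\geq r/2\}}(e+|m|)\lesssim\cE.
\end{equation}
We call a smooth vector field $Z$ \emph{tangent} if $Z\cdot n=0$ on $\Gamma$. In that case $Z\cdot\nabla\chi=0$ and $|Z\cdot\xi|\lesssim\delta$. By Lemma \ref{lem:alg},
\begin{equation}\label{eq:Zm}
|Z\cdot\nabla m|\lesssim\sqrt{e\fx}.
\end{equation}

\begin{lemma}\label{lem:m}
For $f\in H^1$ and any fixed tangent field $Z$,
\[
\int|m||f|\lesssim\sqrt\cE\,\|f\|_{H^1},\qquad\|Z\cdot\nabla m\|_{H^{-1}}\lesssim\sqrt\cE.
\]
\end{lemma}

\begin{proof}
The one-dimensional Sobolev inequality gives $\int_{\Gamma_0}\sup_{|s|<r}|f|^2\dd y\lesssim\|f\|_{H^1}^2$. The first bound then follows from \eqref{eq:line} and \eqref{eq:far}.

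For the second, let $f=(1-\Delta)^{-1}(Z\cdot\nabla m)$. As $Z\cdot\nabla m=\dive(mZ)-m\dive Z$ and $|m|\leq1$, the function $f$ is continuous, lies in $H^1$, and satisfies $\|f\|_{L^\infty}\lesssim1$. By \eqref{eq:line}--\eqref{eq:Zm},
\[
\|f\|_{H^1}^2=\int f\,Z\cdot\nabla m\lesssim\sqrt\cE\,\|f\|_{H^1}+\cE\|f\|_{L^\infty}.
\]
Thus $\|f\|_{H^1}^2\lesssim\cE$.
\end{proof}

\subsection{Bounds on the velocity}
We use the space $GSBD^2$ of \cite{DM}. Its elements $f$ have an approximate symmetric gradient $\D^{ap}f\in L^2$ and a jump set $J_f$ of finite $\mathcal H^{d-1}$ measure. Theorem 4.1 of \cite{CCS} states the following. If $O\subset\R^d$ is a bounded Lipschitz domain and $f\in GSBD^2(O)$, then there are $\bar f\in H^1(O)$ and a set $O'\subset O$ such that $\bar f=f$ on $O\setminus O'$ and
\begin{equation}\label{eq:CCS}
\operatorname{Per}(O')\leq C_O\mathcal H^{d-1}(J_f),\qquad\|\D\bar f\|_{L^2(O)}\leq C_O\|\D^{ap}f\|_{L^2(O)}.
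\end{equation}

\begin{lemma}\label{lem:korn}
Let $\tv$ be a Lipschitz field. Set $U=u-\tv$, $\D U=\D u-\D\tv$ and $\|U\|_*^2=\int\rho|U|^2+\mu|\D U|^2$. There exists $\bar U\in H^1(\T^d)$ with $\|\bar U\|_{H^1}\lesssim\|U\|_*$ and
\[
\|\mathbf 1_I(\rho)U-\bar U\|_{L^1}+\|\mathbf 1_I(\rho)\D U-\D\bar U\|_{L^1}\lesssim\sqrt{\cE+\eps}\,\|U\|_*.
\]
The constants do not depend on $\tv$.
\end{lemma}

\begin{proof}
If $\cE$ is not small we take $\bar U=0$. Assume therefore that it is small. On $\{\frac12\rho_-<\rho<\frac34\rho_-\}$ we have $|\nabla\rho|\lesssim e=\fx$. By the coarea formula, $\operatorname{Per}\{\rho>c\}\lesssim\cE$ for some $c\in(\frac12\rho_-,\frac34\rho_-)$.

Take $k=1$ on $[\frac12\rho_-,\infty)$ in \eqref{eq:chain}. Then $k(\rho)U$ has an integrable symmetric gradient. Its product $f=U\mathbf 1_{\{\rho>c\}}$ with the indicator function of a set of finite perimeter belongs to $GSBD^2$, and
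\[
\D^{ap}f=\mathbf 1_{\{\rho>c\}}\D U,\qquad\mathcal H^{d-1}(J_f)\lesssim\cE,\qquad\|f\|_{L^2}+\|\D^{ap}f\|_{L^2}\lesssim\|U\|_*.
\]
Apply \eqref{eq:CCS} to the periodic extension of $f$ on $O=(-1,2)^d$. The isoperimetric inequality gives $|O'|\lesssim\cE^{d/(d-1)}\lesssim\cE$, so $|O\setminus O'|\geq1$. The norm of a rigid motion is controlled by its $L^2$ norm on any subset of $O$ of measure at least one. Korn's inequality therefore yields $\|\bar f\|_{H^1(O)}\lesssim\|U\|_*$.

Let $\bar U=\sum_{j\in\mathbb Z^d}(\varphi\bar f)(\cdot+j)$, where $\varphi\in C_c^\infty(O)$ and $\sum_j\varphi(\cdot+j)=1$. By \eqref{eq:weight}, outside a set of measure $O(\cE+\eps)$ we have $\rho\in I$ and $\bar U=f=U$. There we also have $\D\bar U=\D U$ a.e., by the locality of approximate derivatives. The Cauchy--Schwarz inequality on the exceptional set gives the claim.
\end{proof}

\section{Acoustic waves}\label{sec:ac}

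Sound enters the problem in two ways. In the bulk it enforces incompressibility in the mean. Inside the interface it enforces equipartition of the energy in the mean. The second effect is the main result of this section.

\begin{theorem}\label{thm:equi}
For every fixed $a\in C^\infty([0,T]\times\T^d)$ and all $t\in[0,T]$,
\[
\Big|\int_0^t\!\!\int a\,\fd\Big|\lesssim\sqrt\eps+\int_0^t\cE\dd t'.
\]
\end{theorem}

We begin with the first effect. The next lemma applies to each phase separately, which is why no mass crosses the interface in the limit.

\begin{lemma}\label{lem:div}
For a fixed smooth $a$ and a fixed Lipschitz function $g$ with compact support in $(0,\infty)$, we have $\big|\int_0^t\int a\,g(\rho)\dive u\big|\lesssim\sqrt\eps$.
\end{lemma}

\begin{proof}
Choose $k\in C_c^\infty(0,\infty)$ with $k(\rho_\pm)=0$ and $-\rho_\pm k'(\rho_\pm)=g(\rho_\pm)$. The functions $k$ and $g-(k-\rho k')$ are $O(\sqrt W)$, and they are supported where $\rho,\mu\gtrsim1$. By \eqref{eq:chain},
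\[
(k-\rho k')\dive u=\partial_tk(\rho)+\dive(k(\rho)u).
\]
Multiply by $a$, integrate by parts and use \eqref{eq:basic}.
\end{proof}

We turn to the interface. A velocity $V$ dilates the profile $\theta$ through the continuity equation if $(\theta V)'=z\theta'$. Accordingly we set
\[
V(z)=\frac1{\theta(z)}\int_{-\infty}^zz'\theta'(z')\dd z'.
\]
Thanks to \eqref{eq:centre}, $V$ and its derivatives decay exponentially at both ends. Let $V_\eps$ be the product of $V$ with a standard cut-off which is supported in $|z|\leq r/(4\eps)$ and equals one on half of that interval.

The field $V$ has to be centred at the actual interface, whose distance from $\Gamma$ may be much larger than $\eps$. We define the position $h(t,y)$ as the truncation to $[-r/2,r/2]$ of
\[
-\int_{-r}^rm\dd s+\eps\int_\R\big(F(\theta(z))-\mathbf 1_{\{z>0\}}\big)\dd z.
\]
For $|h'|\leq r/2$, the one-dimensional version of \eqref{eq:T} on the line $(t,y)$ is
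\[
\cJ(h')=\int_{-r}^r\Big(\frac p\eps+\frac\eps2(\rho K'+3K)(\partial_s\rho)^2\Big)V_\eps'\Big(\frac{s-h'}\eps\Big)+\rho K\partial_s\rho\,V_\eps''\Big(\frac{s-h'}\eps\Big)\dd s.
\]

\begin{lemma}\label{lem:1d}
On almost every line, and for all $|h'|\leq r/2$,
\[
\Big|\cJ(h')-\int_{-r}^r\fd\dd s\Big|\lesssim\fe+\eps+\min\Big\{1,\frac{|h'-h|^2}{\eps^2}\Big\}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:growth} and \eqref{eq:line}, both terms on the left are $O(1+\fe)$. We may thus assume that $\fe$ and $|h'-h|/\eps$ are small.

\emph{Step 1: $\rho$ is close to the profile.} Let $b_0=\sqrt{2W/K}$ on $[\rho_-,\rho_+]$ and $b_0=-\sqrt{2W/K}$ elsewhere. This function is smooth on $(0,\infty)$, $b_0'(\rho_-)>0>b_0'(\rho_+)$, and $\theta'=b_0(\theta)$. From \eqref{eq:squares},
\begin{equation}\label{eq:ode}
\frac1\eps\int_{-r}^r\big(\eps\sqrt K\partial_s\rho-\sqrt K\,b_0(\rho)\big)^2\dd s\lesssim\fe.
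\end{equation}
As $\int|m||s|\dd s$ is small and $\rho$ is continuous on the line, $F(\rho(s_0))=\frac12$ for some $|s_0|<r/4$. Define $z_0$ by $F(\theta(z_0))=\frac12$, and put
\[
h_0=s_0-\eps z_0,\qquad f(z)=\rho(h_0+\eps z)-\theta(z).
\]
Then $f(z_0)=0$. Consider the largest interval around $z_0$ on which $|f|$ stays below a small constant. On it, \eqref{eq:ode} gives
\[
f'=Bf+g,\qquad B=\int_0^1b_0'(\theta+\tau f)\dd\tau,\qquad\|g\|_{L^2}^2\lesssim\fe.
\]
The coefficient $B$ is bounded, and $B\operatorname{sgn}z\leq-c<0$ for $|z|$ larger than a constant. Integrating away from $z_0$ in both directions, we find $|f|\lesssim e^{-c|\cdot|}*|g|\lesssim\sqrt\fe$. Hence the interval is the whole rescaled line, and $\|f\|_{H^1}\lesssim\sqrt\fe$.

Since $|F(\theta+f)-F(\theta)|\lesssim F'(\theta)|f|+f^2$, the definition of $h$ gives $|h-h_0|\lesssim\eps\sqrt{\fe+\eps}$. Recentring at $h'$, we conclude that $\varrho(z)=\rho(h'+\eps z)$ satisfies
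\begin{equation}\label{eq:close}
\|\varrho-\theta\|_{H^1}^2\lesssim\fe+\eps+|h'-h|^2/\eps^2
\end{equation}
on its interval of definition, which contains $\{|z|<r/(2\eps)\}$.

\emph{Step 2: the linear terms cancel.} The contributions of $\nabla_\tau\rho$ and of $V_\eps-V$ are $O(\fe+\eps)$. Up to this error, $\cJ(h')-\int\fd\dd s$ is the integral of
\[
\Lambda[\varrho]=\Big(p+\tfrac12(\varrho K'+3K)\varrho'^2\Big)V'+\varrho K\varrho'V''-\tfrac12K\varrho'^2+W,
\]
where the constitutive functions are evaluated at $\varrho$. For $\|f\|_{L^\infty}$ small, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Lambda[\theta+f]=g_0+g_1f+g_2f'+O(f^2+f'^2),
\end{equation}
with smooth, exponentially decaying functions $g_i(z)$. If $\varrho=\theta+f$ with $f\in C_c^\infty(\R)$, integration by parts shows that
\[
\int_\R\Lambda[\varrho]\dd z=\int_\R\Big(W'+\tfrac12K'\varrho'^2-\frac{\mathrm d}{\mathrm dz}(K\varrho')\Big)\big((\varrho V)'-z\varrho'\big)\dd z.
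\]
Both factors vanish at $\varrho=\theta$, the first by the profile equation and the second by the choice of $V$. The integral therefore vanishes to second order in $f$, which means that $\int g_0=0$ and $g_1=g_2'$.

Now integrate \eqref{eq:taylor} with $f=\varrho-\theta$ from Step 1. The first three terms leave only exponentially small tails and boundary values. The remainder is bounded by \eqref{eq:close}.
\end{proof}

The function $h$ is too rough to be used in a test field, but it varies little on the acoustic scales. We work in a chart of $\Gamma_0$ and write $Y=(t,y)\in\R\times\R^{d-1}$. For $\eta=(\eta_0,\eta')$ let $\eta_\eps=(\eps^{3/2}\eta_0,\eps\eta')$, and set
\[
\omega(Y)^2=\int_{|\eta|<1}\min\Big\{1,\frac{|h(Y-\eta_\eps)-h(Y)|^2}{\eps^2}\Big\}\dd\eta.
\]

\begin{lemma}\label{lem:osc}
If $Q$ is a fixed compact subset of the chart and $t>2\eps$, then
\[
\int_\eps^{t-\eps}\!\!\int_Q\omega^2\dd Y\lesssim\eps+\int_0^t\cE\dd t'.
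\]
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, $F$ belongs to $W^{1,1}$ in space-time, and hence so does $h$. From \eqref{eq:ZN} and \eqref{eq:line} we get $|\nabla_yh|\lesssim\sqrt\fe+\fe$. Also by \eqref{eq:chain},
\[
|\partial_t(F\circ X)|\lesssim(1+|u-v|)|\nabla F|+F'(\rho)|\dive u|.
\]
Here $|\nabla F|\lesssim e$, $|\nabla F|^2\lesssim e/\eps$, $F'^2\lesssim\eps e$, and $\rho,\mu\gtrsim1$ wherever $F'\neq0$. Using Cauchy--Schwarz in $s$ and \eqref{eq:line}, we obtain
\[
|\nabla_yh|+\sqrt\eps\,|\partial_th|\lesssim\sqrt\ff+\ff,\qquad\ff=\fe+\eps+\eps^2\int_{-r}^r\mu|\D u|^2\dd s.
\]
Therefore $|h(Y-\eta_\eps)-h(Y)|\lesssim\eps\int_0^1(\sqrt\ff+\ff)(Y-\tau\eta_\eps)\dd\tau$ for a.e. $(Y,\eta)$. For $A,B\geq0$ we have $\min\{1,(A+B)^2\}\leq2A^2+2B$. Hence
\[
\omega(Y)^2\lesssim\int_{|\eta|<1}\int_0^1\ff(Y-\tau\eta_\eps)\dd\tau\dd\eta.
\]
Integrate in $Y$ and use \eqref{eq:basic}.
\end{proof}

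\subsection*{Proof of Theorem \ref{thm:equi}}
By Lemma \ref{lem:alg}, $\delta|\fd|\lesssim\fx$. At the cost of $O(\int_0^t\cE)$, we may therefore restrict the integral to $|s|<r$, and replace $a$ and the Jacobian $J$ of $X$ by their values at $s=0$. We then apply a partition of unity in $y$ and a cut-off in time, the latter at the cost of $O(\eps)$. It remains to estimate
\[
\int a(Y)\int_{-r}^r\fd\dd s\dd Y,
\]
where now $a$ is supported in $(\eps,t-\eps)\times Q$ and $|a|+|\nabla_ya|+\eps|\partial_ta|\lesssim1$.

\emph{The test field.} Let $j\geq0$ be a smooth function of integral one, supported in $|\eta|<1$. Define
\[
\varphi(Y,s)=\eps\int j(\eta)\,V_\eps\Big(\frac{s-h(Y-\eta_\eps)}\eps\Big)\dd\eta,\qquad\Phi=\frac{a\varphi}J\,n.
\]
The field $\Phi$ is smooth and is supported in $|s|<r$. Derivatives of $\varphi$ in $Y$ fall on $j$. Since $\int\nabla j=0$, in such derivatives we may subtract $V_\eps((s-h(Y))/\eps)$ under the integral. Thus on each line, for $1\leq q\leq\infty$,
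\begin{equation}\label{eq:phi}
\begin{aligned}
\eps^{-1}\|\varphi\|_{L^q_s}+\|\partial_s\varphi\|_{L^q_s}+\eps\|\partial_s^2\varphi\|_{L^q_s}&\lesssim\eps^{1/q},\\
\|\nabla_y\varphi\|_{L^q_s}+\eps\|\nabla_y\partial_s\varphi\|_{L^q_s}+\sqrt\eps\,\|\partial_t\varphi\|_{L^q_s}&\lesssim\eps^{1/q}\omega.
\end{aligned}
\end{equation}
As $\omega\lesssim1$, we get $\|\nabla\Phi\|_{L^\infty}\lesssim1$ and $\|\nabla\Phi\|_{L^1}\lesssim\eps$. Since $\int W\dd s\lesssim\eps(1+\fe)$, we also get
\begin{equation}\label{eq:phiW}
\int_{-r}^r(1+W)\big(|\partial_t\varphi|^2+\eps|\nabla_y\partial_s\varphi|^2\big)\dd s\lesssim\omega^2+\fe.
\end{equation}

\emph{Inertia and viscosity.} We insert $\Phi$ in the momentum equation. There are no boundary terms in time, and the defect contributes $O(\int_0^t\cE)$. By \eqref{eq:basic} and \eqref{eq:weight},
\[
\int_0^t\!\!\int|\mathbb S||\nabla\Phi|\lesssim\sqrt\eps,\qquad
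\int\rho|u|^2|\nabla\Phi|\lesssim\int\rho|u-v|^2+\int\rho|\nabla\Phi|\lesssim\cE+\eps.
\]
At fixed $x$ we have $|\partial_t\Phi|\lesssim|\partial_t\varphi|+|\varphi|/\eps+|\nabla\Phi|$. The last two terms contribute $O(\sqrt\eps)$ to $\int\rho|u||\partial_t\Phi|$, by Cauchy--Schwarz and \eqref{eq:weight}. For the first term, \eqref{eq:weight}, \eqref{eq:phi} and \eqref{eq:phiW} give
\[
\int\rho|u||\partial_t\varphi|\lesssim\int\rho|\partial_t\varphi|+\rho|u-v|^2+\rho|\partial_t\varphi|^2\lesssim\sqrt\eps+\cE+\int_Q\omega^2\dd y,
\]
where the integrals are restricted to $y\in Q$, $|s|<r$. With Lemma \ref{lem:osc} we conclude that
\begin{equation}\label{eq:Tsmall}
\Big|\int_0^t\cT(\Phi)\dd t'\Big|\lesssim\sqrt\eps+\int_0^t\cE\dd t'.
\end{equation}

\emph{The stress.} We have $\dd x=J\dd y\dd s$ and $\dive\Phi=a\,\partial_s\varphi/J$. Moreover
\[
\nabla\Phi=\frac aJ\,n\otimes\nabla\varphi+O(|\varphi|),\qquad\nabla\dive\Phi=\frac aJ\nabla\partial_s\varphi+O(|\partial_s\varphi|).
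\]
Separating normal and tangential derivatives in \eqref{eq:T}, we find
\[
\cT(\Phi)=\int a(Y)\int j(\eta)\,\cJ\big(h(Y-\eta_\eps)\big)\dd\eta\dd y+R.
\]
Here $\cJ$ is computed on the line $Y$, and $|R|$ is bounded by a multiple of the integral over $Q\times(-r,r)$ of
\[
\eps K|\nabla_\tau\rho|^2+\eps K|\partial_s\rho||\nabla_\tau\rho||\nabla_y\varphi|+\eps\rho K|\nabla_\tau\rho||\nabla_y\partial_s\varphi|+e|\varphi|+\eps\rho K|\nabla\rho||\partial_s\varphi|.
\]
On each line, the first term integrates to $O(\fe)$. By \eqref{eq:line} and \eqref{eq:phi}, the second integrates to $O(\omega(\sqrt\fe+\fe))=O(\omega^2+\fe)$. The third is at most a multiple of $\fx+\eps(1+W)|\nabla_y\partial_s\varphi|^2$, so \eqref{eq:phiW} applies. The last two terms have total integral $O(\eps)$, by \eqref{eq:basic} and \eqref{eq:weight}. Hence $|R|\lesssim\eps+\cE+\int_Q\omega^2\dd y$.

By Lemma \ref{lem:1d}, replacing $\cJ(h(Y-\eta_\eps))$ by $\int\fd\dd s$ produces an error with the same bound. The theorem now follows from \eqref{eq:Tsmall} and Lemma \ref{lem:osc}. \qed

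\section{Convergence to the limiting system}\label{sec:conv}

Since $v$ is continuous and divergence free, on $\Gamma$ we have $\nabla v^+-\nabla v^-=b\otimes n$ with $b\cdot n=0$. If $\mu_+=\mu_-$, the tangential part of the stress condition in \eqref{eq:TP} gives $b=0$. We extend $b$ to a smooth tangent field, and take it to be zero in that case.

Let $\ell\in C^1([0,T])$ be a length, to be chosen later, with
\begin{equation}\label{eq:ell}
\eps^{1/d}\leq\ell\leq\tfrac13,\qquad|\ell'|^2\leq\ell,
\end{equation}
and let $L=|\log\ell|$. No constant below depends on $\ell$. Note that $\eps L^2\lesssim\ell$. We define the corrector $w$ and the relative velocity $U$ by
\begin{equation}\label{eq:w}
G=m\,b\otimes\xi,\qquad w=\mathbf P\Delta^{-1}e^{\ell^2\Delta}\dive G,\qquad\tv=v+w,\qquad U=u-\tv.
\end{equation}
We also set $P=\I-\xi\otimes\xi$ and $\cV=\int\mu|\D U|^2$. Since $\dive\tv=0$, we have $\dive U=\dive u$. From \eqref{eq:chain} and $\md\chi=0$,
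\begin{equation}\label{eq:mt}
\md m=-\dive\big(F(u-v)\big)+(F-\rho F')\dive u.
\end{equation}
In particular $w\in H^1(0,T;C^k(\T^d))$ for every $k$. The following bounds are proved in Appendix \ref{app:cor}.

\begin{proposition}\label{prop:cor}
The corrector satisfies
\begin{enumerate}[(i)]
\item $\|w\|_{L^\infty}\lesssim1$, $\|\nabla w\|_{L^\infty}\lesssim L$ and $\int\rho|w|^2\lesssim\cE+\eps$;
\item $\|\nabla w-G\|_{L^2}^2\lesssim\cE+\ell$;
\item $\int e\,(|w|+|\nabla w\,P|)^2\lesssim L^2\cE$ and $\int|m||w|\lesssim L\cE$;
\item $\int\rho|\md w|^2\lesssim\cE+\ell+\cV$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:rei}
There is $C_1\geq1$ such that, for a.e. $t$,
\begin{equation}\label{eq:rei}
\cE(t)+\int_0^t\cV\dd t'\leq C_1(\cE^0+\sqrt\eps)+C_1\int_0^tL(\cE+\ell)\dd t'.
\end{equation}
If $\mu_+=\mu_-$, the same holds with $L$ replaced by $1$ and $\ell$ by $\eps$.
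\end{proposition}

\begin{proof}
Let $\tilde\cE$ be defined as $\cE$, with $\tv$ in place of $v$. By Proposition \ref{prop:cor}(i), $\tilde\cE+\eps\sim\cE+\eps$.

\emph{Step 1: the balance of $\tilde\cE$.} We test the momentum equation with $\tv$ and the continuity equation with $\frac12|\tv|^2$. This is justified by mollification, because $v$ is Lipschitz and $\cT(\Phi)=\int M:\nabla\Phi$ for divergence free $\Phi$. Combined with the energy inequality, this gives
\begin{multline*}
\Big[\cD+\int\tfrac12\rho|U|^2+e\Big]_0^t+\int_0^t\!\!\int\mathbb S:\D U\\
\leq-\int_0^t\!\!\int\big(\rho U\cdot(\partial_t\tv+u\cdot\nabla\tv)+M:\nabla\tv\big)+C\int_0^tL\cD\dd t'.
\end{multline*}
By \eqref{eq:growth}, $\mathbb S:\D U\geq c\mu|\D U|^2+2\mu\D\tv:\D U$ for some $c>0$. By \eqref{eq:chain} and \eqref{eq:mt},
\begin{align*}
-\frac{\mathrm d}{\mathrm dt}\int\xi\cdot N&=-\int N\cdot(\partial_t\xi+u\dive\xi)-\sigma\int\rho F'\dive u\dive\xi,\\
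\frac{\mathrm d}{\mathrm dt}\int m\vartheta&=\int m\,\md\vartheta+F(u-v)\cdot\nabla\vartheta+(F-\rho F')\vartheta\dive u.
\end{align*}
The two terms containing $\rho F'$ have time integral $O(\sqrt\eps)$, by Lemma \ref{lem:div}. We write $u=\tv+U$ and integrate $N\cdot U\dive\xi$ by parts, using \eqref{eq:chain}. Adding up, we obtain
\begin{equation}\label{eq:bal}
\tilde\cE(t)+c\int_0^t\cV\dd t'\leq\tilde\cE(0)+C\sqrt\eps+\int_0^t\big(R_1+R_2+R_3+R_4+CL\cD\big)\dd t',
\end{equation}
where
\begin{align*}
R_1&=-\int\rho U\cdot\big(\md w+(U+w)\cdot\nabla\tv\big),\\
R_2&=-\int\big(M:\nabla\tv+N\cdot(\partial_t\xi+\tv\dive\xi)\big),\\
R_3&=-\int\big(\rho U\cdot\md v+2\mu\D\tv:\D U\big)+\sigma\int F(U\cdot\nabla\dive\xi+\dive\xi\dive U),\\
R_4&=\int m\,\md\vartheta+Fw\cdot\nabla\vartheta+F(U\cdot\nabla\vartheta+\vartheta\dive U).
\end{align*}
Let $\bar U$ be given by Lemma \ref{lem:korn}. We have $\|U\|_*^2\lesssim\cE+\eps+\cV$. We write $A\simeq B$ if
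\[
|A-B|\lesssim L(\cE+\ell)+\sqrt{(\cE+\ell)\cV}.
\]
In particular $\sqrt{\cE+\ell}\,\|U\|_*\simeq0$. Parts (i) and (iv) of Proposition \ref{prop:cor} show that $R_1\simeq0$.

\emph{Step 2: the surface terms.} The field
\[
\dive(\tv\otimes\xi-\xi\otimes\tv)=\nabla\tv\,\xi+\tv\dive\xi-\tv\cdot\nabla\xi
\]
is bounded and divergence free, so it is orthogonal to $N=\sigma\nabla F$. Together with \eqref{eq:M}, this yields
\[
R_2\simeq-\int N\cdot(Z_v+Z_w)-\int\fd\;\xi\cdot\nabla\tv\,\xi,
\]
where
\[
Z_v=\md\xi+P(\nabla v)^T\xi,\qquad Z_w=w\cdot\nabla\xi+P(\nabla w)^T\xi.
\]
The function $\md s$ vanishes on $\Gamma$. Differentiating it tangentially, we see that $Z_v=0$ on both sides of $\Gamma$. Hence $|Z_v|\lesssim\delta$, and
\[
Z_v\cdot\xi=\zeta\zeta'\,\md s+(1-|\xi|^2)\,\xi\cdot\nabla v\,\xi=O(\delta^2).
\]
Lemma \ref{lem:alg} then gives $|N\cdot Z_v|\lesssim\fx$.

Next, $|Z_w|\lesssim|w|+|\nabla w\,P|$ and $|Z_w\cdot\xi|\lesssim\delta|w|+L\delta^2$. Also $\xi\cdot\nabla w\,\xi=-\operatorname{tr}(\nabla w\,P)$, because $\dive w=0$. Therefore
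\[
|N\cdot Z_w|+|\fd\;\xi\cdot\nabla w\,\xi|\lesssim\sqrt{e\fx}\,(|w|+|\nabla w\,P|)+L\fx,
\]
and the integral of this is $O(L\cE)$ by Proposition \ref{prop:cor}(iii). Finally, $b\cdot n=0$ implies $\xi\cdot\nabla v\,\xi=\xi\cdot\nabla v^+\xi+O(\delta)$. Since $\delta|\fd|\lesssim\fx$, we arrive at
\begin{equation}\label{eq:R2}
R_2\simeq-\int(\xi\cdot\nabla v^+\xi)\,\fd.
\end{equation}

\emph{Step 3: the stress balance.} Set
\[
\Sigma^+=2\mu_+\D v^+-(\pi^++\sigma\dive\xi)\I,\qquad\Sigma^-=2\mu_-\D v^--\pi^-\I,
\]
and $\Sigma=\chi\Sigma^++(1-\chi)\Sigma^-$. System \eqref{eq:TP} says that the rows of $\Sigma^+-\Sigma^-$ are tangent fields and that, in distributions on $\T^d$,
\begin{equation}\label{eq:Sigma}
\dive\Sigma=\bar\rho\,\md v-\sigma\chi\nabla\dive\xi.
\end{equation}
By \eqref{eq:weight}, the set $\{\rho\notin I\}$ contributes $O(L\sqrt\eps\,\|U\|_*)\simeq0$ to $R_3$. Here we use that $\rho,\mu\gtrsim1$ wherever $F\neq0$.

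We have $\nabla v+G=F\nabla v^++(1-F)\nabla v^-+O(\delta|m|)$. For $\rho\in I$ we also have
\[
F|\mu(\rho)-\mu_+|+(1-F)|\mu(\rho)-\mu_-|\lesssim\sqrt W,\qquad|\rho-\bar\rho|\lesssim\sqrt W+|m|.
\]
By Proposition \ref{prop:cor}(ii) it follows that
\[
\big\|\mathbf 1_I(\rho)\big(\mu\D\tv-F\mu_+\D v^+-(1-F)\mu_-\D v^-\big)\big\|_{L^2}^2\lesssim\cE+\ell.
\]
After this replacement all coefficients in $R_3$ are bounded on $\{\rho\in I\}$, so Lemma \ref{lem:korn} lets us pass from $U$ to $\bar U$. In the terms without derivatives of $\bar U$, Lemma \ref{lem:m} and \eqref{eq:basic} then let us replace $\rho\mathbf 1_I(\rho)$ by $\bar\rho$ and $F$ by $\chi$. With $\pi_F=F\pi^++(1-F)\pi^-$ and \eqref{eq:Sigma}, the result is
\begin{align*}
R_3&\simeq-\int\dive\Sigma\cdot\bar U-\int\big(F\Sigma^++(1-F)\Sigma^-\big):\nabla\bar U-\int\pi_F\dive\bar U\\
&=\big\langle\dive\big(m(\Sigma^+-\Sigma^-)\big),\bar U\big\rangle-\int\pi_F\dive\bar U.
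\end{align*}
The first term is $O(\sqrt\cE\,\|\bar U\|_{H^1})\simeq0$, by Lemma \ref{lem:m}. Fix $k\in C_c^\infty(0,\infty)$ with $k=1$ on $I$. Using Lemma \ref{lem:korn} and \eqref{eq:weight} once more, we get
\begin{equation}\label{eq:R3}
R_3\simeq-\int\big(\pi^+kF+\pi^-k(1-F)\big)\dive u.
\end{equation}

\emph{Step 4: the phase error.} Since $\md\vartheta=O(\delta)$, the first term of $R_4$ is $O(\cE)$. Since $\vartheta=0$ on $\Gamma$, we have $\int\chi\dive(\vartheta f)=0$ for all $f\in H^1$. Passing to $\bar U$ as in Step 3, we find
\[
R_4\simeq\int m\,w\cdot\nabla\vartheta+m\,\bar U\cdot\nabla\vartheta+m\vartheta\dive\bar U\simeq0.
\]
Here we used Proposition \ref{prop:cor}(iii), Lemma \ref{lem:m} and $\|m\vartheta\|_{L^2}^2\lesssim\cE$.

\emph{Conclusion.} The time integrals of the right-hand sides of \eqref{eq:R2} and \eqref{eq:R3} are bounded by Theorem \ref{thm:equi} and Lemma \ref{lem:div}. We insert these bounds in \eqref{eq:bal} and absorb $\cV$ by Young's inequality. This proves \eqref{eq:rei}. If $\mu_+=\mu_-$, then $G=0$ and $w=0$. Since $L$ and $\ell$ entered only through $w$, the same proof gives the last assertion.
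\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Let
\[
\ell_0=C_1(\cE^0+\eps^{1/d}),\qquad\ell(t)=\ell_0^{\exp(-2C_1t)}.
\]
In view of \eqref{eq:basic} we may assume that $\ell_0$ is small. Then $\ell'=2C_1L\ell$ and \eqref{eq:ell} holds on $[0,T]$. Subtracting $\ell(t)=\ell_0+2C_1\int_0^tL\ell$ from \eqref{eq:rei}, we get
\[
\cE(t)-\ell(t)+\int_0^t\cV\dd t'\leq C_1\int_0^tL(\cE-\ell)\dd t'.
\]
Gronwall's lemma, applied to $(\cE-\ell)_+$, gives $\cE\leq\ell$. It follows that $\int_0^T\cV\leq\ell(T)$.

By Lemma \ref{lem:m} and \eqref{eq:basic},
\[
\|m\|_{L^1}\lesssim\sqrt\cE,\qquad\|\rho-\bar\rho\|_{L^1}\lesssim\|m\|_{L^1}+\int(\sqrt W+W)\lesssim\sqrt{\cE+\eps}.
\]
By \eqref{eq:weight} and Proposition \ref{prop:cor},
\[
\int\mu|\nabla w|^2\lesssim\|m\|_{L^1}+\cE+\ell+\eps L^2\lesssim\sqrt\ell.
\]
This proves the estimate with $\alpha=e^{-2C_1T}/(2d)$. If $\mu_+=\mu_-$, Gronwall's lemma applies directly to the second form of \eqref{eq:rei}.

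Finally, suppose that $\cE^0\to0$. Then $F\to\chi$ in $L^\infty L^1$, and $\fx,\fd\to0$ in the same space. Thus $N\rightharpoonup\sigma\nabla\chi=\sigma n\,\mathcal H^{d-1}|_{\Gamma(t)}$. The limits of $e$ and $M$ follow from $e=\xi\cdot N+\fx$ and \eqref{eq:M}. \qed

\appendix

\section{Existence of dissipative solutions}\label{app:ex}

We prove Proposition \ref{prop:ex} by a standard Galerkin argument. Here $\eps$ is fixed.

Let $u_k(t)$ be a trigonometric polynomial of degree at most $k$, with $u_k(0)$ the projection of $u^0$. Let $\rho_k$ solve the continuity equation with velocity $u_k$ and datum $\rho^0$, and impose the momentum equation against the same polynomials. The contraction principle gives a local solution with $\rho_k$ smooth in $x$ and positive. Testing with $u_k$ gives the energy equality.

The energy and the mass bound $\rho_k$ in $L^\infty H^1$. By Korn's inequality and the positivity of the mass, they also bound $u_k$ in $L^2H^1$. For fixed $k$ all norms of $u_k(t)$ are equivalent, so $\rho_k$ stays smooth and bounded below on finite time intervals. The energy then bounds $u_k(t)$, and the solution is global.

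By the Aubin--Lions lemma, along a subsequence $\rho_k\to\rho$ in $C([0,T];L^2)$ and almost everywhere, while $u_k\rightharpoonup u$ in $L^2H^1$. This identifies the weak limits of $\rho_ku_k$, $\sqrt{\rho_k}u_k$, $\rho_k\nabla\rho_k$ and of the viscous stress. It also gives (i) and (ii) of Definition \ref{def:sol}.

Let $\mathcal R_1,\dots,\mathcal R_4$ be the weak-$*$ limits in $L^\infty(0,T;\mathcal M(\T^d))$ of
\begin{gather*}
\rho_ku_k\otimes u_k-\rho u\otimes u,\qquad\eps(\nabla\rho_k\otimes\nabla\rho_k-\nabla\rho\otimes\nabla\rho),\\
\big(W(\rho_k)-W(\rho)\big)/\eps,\qquad\big(p(\rho_k)-p(\rho)\big)/\eps.
\end{gather*}
By weak lower semicontinuity, $\mathcal R_1$ and $\mathcal R_2$ are positive semidefinite. Fatou's lemma, applied to $C(1+W)\pm p\geq0$, gives $|\mathcal R_4|\leq C\mathcal R_3$. Define
\[
\cD(t)=\big(\tfrac12\operatorname{tr}\mathcal R_1+\tfrac12\operatorname{tr}\mathcal R_2+\mathcal R_3\big)(t,\T^d).
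\]
The energies converge weakly-$*$ in $L^\infty(0,T)$ to $E+\cD$, and the dissipation is lower semicontinuous. This gives (iv). The error in the limiting momentum equation is the pairing of $\nabla\Phi$ with $\mathcal R_1+\mathcal R_2+(\frac12\operatorname{tr}\mathcal R_2+\mathcal R_4)\I$. Its total variation is at most $C_0\cD$, where $C_0$ depends only on $d$ and \eqref{eq:growth}. This gives (iii). \qed

\section{Estimates for the corrector}\label{app:cor}

We prove Proposition \ref{prop:cor}. Write $w=\mathcal K_\ell*G$. The symbol of $\mathcal K_\ell$ is a function which is smooth away from the origin and homogeneous of degree $-1$, multiplied by a Gaussian at frequency $1/\ell$. A dyadic decomposition gives the usual bounds
\begin{equation}\label{eq:ker}
|\nabla^j\mathcal K_\ell(x)|\lesssim(|x|+\ell)^{1-d-j},\qquad j=0,1,2.
\end{equation}
Put $k_\ell(x)=(|x|+\ell)^{1-d}$. For a Lipschitz field $Z$,
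\[
Z\cdot\nabla w(x)-\sum_i\mathcal K_\ell*\partial_i(Z_iG)(x)=\int(Z(x)-Z(x'))\cdot\nabla\mathcal K_\ell(x-x')\,G(x')\dd x',
\]
and therefore
\begin{equation}\label{eq:comm}
\Big|Z\cdot\nabla w-\sum_i\mathcal K_\ell*\partial_i(Z_iG)\Big|\lesssim k_\ell*|m|.
\end{equation}
The function $k_\ell$ is bounded by a multiple of the kernel of $(1-\Delta)^{-1/2}$ on $\T^d$. Lemma \ref{lem:m} thus gives
\begin{equation}\label{eq:km}
\|k_\ell*|m|\|_{L^2}\lesssim\big\||m|\big\|_{H^{-1}}\lesssim\sqrt\cE,\qquad\|k_\ell*|m|\|_{L^\infty}\lesssim1.
\end{equation}

\emph{Proof of (i).} We have $|w|\lesssim k_\ell*|m|$ and $\|\nabla\mathcal K_\ell\|_{L^1}\lesssim L$. The claims follow from \eqref{eq:km} and \eqref{eq:weight}.

\emph{Proof of (ii).} Since $G$ is bounded in $L^\infty\cap BV$, we have $\|G-e^{\ell^2\Delta}G\|_{L^2}^2\lesssim\ell$. It remains to estimate $G-\nabla\mathbf P\Delta^{-1}\dive G$. Its mean is $O(\|m\|_{L^1})=O(\sqrt\cE)$. At a nonzero frequency with direction $\varsigma$, its Fourier coefficient is
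\[
\hat G(\I-\varsigma\otimes\varsigma)+(\varsigma\cdot\hat G\varsigma)\,\varsigma\otimes\varsigma.
\]
Its $L^2$ norm is therefore controlled by the mean and by the $H^{-1}$ norms of $\partial_lG_{ij}-\partial_jG_{il}$ and $\sum_i\partial_iG_{ij}$. Up to smooth multiples of $m$, these expressions equal
\[
b_i(\xi_j\partial_l-\xi_l\partial_j)m\qquad\text{and}\qquad\xi_j\,b\cdot\nabla m.
\]
Both are derivatives of $m$ along tangent fields, so Lemma \ref{lem:m} bounds all these norms by $C\sqrt\cE$.

\emph{Proof of (iii).} The columns of $P$ are tangent fields. By (i), \eqref{eq:comm} and \eqref{eq:Zm}, the function $f=|w|+|\nabla w\,P|$ satisfies
\[
f\lesssim\min\big\{L,\;k_\ell*(|m|+\sqrt{e\fx})\big\}.
\]
Let $f^*(y)=\sup_{|s|\leq r/2}f(X(t,y,s))$. For $|s|,|s'|\leq r$ the distance between $X(t,y,s)$ and $X(t,y',s')$ is at least a multiple of $|y-y'|$. By \eqref{eq:line} and \eqref{eq:far},
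\[
f^*\lesssim\mathcal A\sqrt\fe+\min\{L,\mathcal A\fe+\cE\},\qquad\mathcal Ag(y)=\int_{\Gamma_0}\frac{g(y')\dd y'}{(|y-y'|+\ell)^{d-1}}.
\]
Since $\Gamma_0$ has dimension $d-1$, Schur's test shows that $\mathcal A$ has norm $O(L)$ on $L^1(\Gamma_0)$ and on $L^2(\Gamma_0)$. Hence $\int_{\Gamma_0}(f^*)^2\lesssim L^2\cE$. Using \eqref{eq:line}, \eqref{eq:far} and $f^*\lesssim L$, we conclude that
\begin{gather*}
\int ef^2\lesssim\int_{\Gamma_0}(1+\fe)(f^*)^2\dd y+L^2\cE\lesssim L^2\cE,\\
\int|m||w|\lesssim\int_{\Gamma_0}\sqrt\fe\,f^*\dd y+\cE\lesssim L\cE.
\end{gather*}

\emph{Proof of (iv).} Since $\dive v=0$, estimate \eqref{eq:comm} with $Z=v$ gives
\[
\md w=\mathcal K_\ell*\md G+2\ell\ell'\,\Delta\mathcal K_\ell*G+O(k_\ell*|m|).
\]
By \eqref{eq:mt} and Lemma \ref{lem:m}, $\|\md G\|_{H^{-1}}^2\lesssim\cE+\cV$. Here we again use that $\rho,\mu\gtrsim1$ on the support of $F$. The first term thus has $L^2$ norm $O(\sqrt{\cE+\cV})$, and $L^\infty$ norm $O(\ell^{-d/2}\sqrt{\cE+\cV})$ by the smoothing of the heat kernel. By \eqref{eq:ker} and \eqref{eq:ell}, the second term is bounded by $C|\ell'|\leq C\sqrt\ell$. The third is estimated in \eqref{eq:km}. Since $\eps\ell^{-d}\leq1$, the claim follows from \eqref{eq:weight}. \qed

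\begin{thebibliography}{99}

\bibitem{ADKK} H.~Abels, J.~Daube, C.~Kraus, and D.~Kr\"oner, \emph{The sharp-interface limit for the Navier--Stokes--Korteweg equations}, in Theory, Numerics and Applications of Hyperbolic Problems I, Springer Proc. Math. Stat. 236, 2018.

\bibitem{AFM} H.~Abels, J.~Fischer, and M.~Moser, \emph{Approximation of classical two-phase flows of viscous incompressible fluids by a Navier--Stokes/Allen--Cahn system}, Arch. Ration. Mech. Anal., 248 (2024).

\bibitem{ALe} H.~Abels and D.~Lengeler, \emph{On sharp interface limits for diffuse interface models for two-phase flows}, Interfaces Free Bound., 16 (2014), pp.~395--418.

\bibitem{AL} H.~Abels and Y.~Liu, \emph{Sharp interface limit for a Stokes/Allen--Cahn system}, Arch. Ration. Mech. Anal., 229 (2018), pp.~417--502.

\bibitem{AMW} D.~M. Anderson, G.~B. McFadden, and A.~A. Wheeler, \emph{Diffuse-interface methods in fluid mechanics}, Annu. Rev. Fluid Mech., 30 (1998), pp.~139--165.

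\bibitem{AHM} P.~Antonelli, L.~E. Hientzsch, and P.~Marcati, \emph{On the low Mach number limit for quantum Navier--Stokes equations}, SIAM J. Math. Anal., 52 (2020); arXiv:1902.00402.

\bibitem{AS} P.~Antonelli and S.~Spirito, \emph{Global existence of finite energy weak solutions of quantum Navier--Stokes equations}, Arch. Ration. Mech. Anal., 225 (2017), pp.~1161--1199.

\bibitem{CCS} F.~Cagnetti, A.~Chambolle, and L.~Scardia, \emph{Korn and Poincar\'e--Korn inequalities for functions with a small jump set}, Math. Ann., 383 (2022), pp.~1179--1216.

\bibitem{DM} G.~Dal Maso, \emph{Generalised functions of bounded deformation}, J. Eur. Math. Soc., 15 (2013), pp.~1943--1997.

\bibitem{DG} B.~Desjardins and E.~Grenier, \emph{Low Mach number limit of viscous compressible flows in the whole space}, Proc. R. Soc. Lond. A, 455 (1999), pp.~2271--2279.

\bibitem{DGKR} W.~Dreyer, J.~Giesselmann, C.~Kraus, and C.~Rohde, \emph{Asymptotic analysis for Korteweg models}, Interfaces Free Bound., 14 (2012), pp.~105--143.

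\bibitem{DS} J.~E. Dunn and J.~Serrin, \emph{On the thermomechanics of interstitial working}, Arch. Ration. Mech. Anal., 88 (1985), pp.~95--133.

\bibitem{FGSW} E.~Feireisl, P.~Gwiazda, A.~\'Swierczewska-Gwiazda, and E.~Wiedemann, \emph{Dissipative measure-valued solutions to the compressible Navier--Stokes system}, Calc. Var. Partial Differential Equations, 55 (2016).

\bibitem{FH} J.~Fischer and S.~Hensel, \emph{Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension}, Arch. Ration. Mech. Anal., 236 (2020), pp.~967--1087.

\bibitem{FLS} J.~Fischer, T.~Laux, and T.~M. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal., 52 (2020), pp.~6222--6233.

\bibitem{HL} S.~Hensel and Y.~Liu, \emph{The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility: convergence rates by a relative energy approach}, SIAM J. Math. Anal., 55 (2023), pp.~4751--4787.

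\bibitem{HKK} K.~Hermsd\"orfer, C.~Kraus, and D.~Kr\"oner, \emph{Interface conditions for limits of the Navier--Stokes--Korteweg model}, Interfaces Free Bound., 13 (2011), pp.~239--254.

\bibitem{HMZ} X.~Huang, W.~Meng, and X.~Zhang, \emph{Global regularity of the multi-dimensional compressible Navier--Stokes--Korteweg system with large initial data}, arXiv:2602.00455 (2026).

\bibitem{JS} R.~L. Jerrard and D.~Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc., 17 (2015), pp.~1487--1515.

\bibitem{K} D.~J. Korteweg, \emph{Sur la forme que prennent les \'equations du mouvement des fluides si l'on tient compte des forces capillaires}, Arch. N\'eerl. Sci. Exactes Nat. (2), 6 (1901), pp.~1--24.

\bibitem{LV} I.~Lacroix-Violet and A.~Vasseur, \emph{Global weak solutions to the compressible quantum Navier--Stokes equation and its semi-classical limit}, J. Math. Pures Appl., 114 (2018), pp.~191--210.

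\bibitem{LM} P.-L. Lions and N.~Masmoudi, \emph{Incompressible limit for a viscous compressible fluid}, J. Math. Pures Appl., 77 (1998), pp.~585--627.

\bibitem{Mo} L.~Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Ration. Mech. Anal., 98 (1987), pp.~123--142.

\bibitem{PS} J.~Pr\"uss and G.~Simonett, \emph{Moving interfaces and quasilinear parabolic evolution equations}, Monographs in Mathematics 105, Birkh\"auser, 2016.

\end{thebibliography}

\end{document}
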